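\documentclass[a4paper,12pt,oneside]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,lettrine,enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{mainexample}{Example}
\theoremstyle{remark}
\newtheorem*{mainremark}{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\db}{\bar\partial}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
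\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title{Exotic harmonic Maa\ss{} forms of weight one\\ via cubic base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\small\noindent
\textbf{Abstract:}
Duke and Li predicted that the Fourier coefficients of a harmonic weak Maa\ss{} form above a newform of weight one are linear forms in logarithms of algebraic numbers. This has been known only for dihedral newforms. We prove it on a set of indices of density one for every tetrahedral newform, and for every octahedral newform with totally real cubic resolvent. At a positive proportion of the primes~$\ell$ we express the coefficient by the logarithm of an explicit $\ell$-unit. The proof rests on a cubic base change for harmonic weak Maa\ss{} forms. We construct it from a theta series attached to the cubic norm form, and we establish its algebraicity by means of formal Fourier--Jacobi series of genus three.
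\\[.3\baselineskip]
\textsf{\textbf{harmonic Maa\ss{} forms}} {\tiny$\blacksquare$}
\textsf{\textbf{mock modular forms}} {\tiny$\blacksquare$}
\textsf{\textbf{Stark units}} {\tiny$\blacksquare$}
\textsf{\textbf{cubic base change}}
\\[.2\baselineskip]
\textsf{\textbf{MSC Primary: 11F37}} {\tiny$\blacksquare$}
\textsf{\textbf{MSC Secondary: 11F27, 11F41, 11F80}}
\end{abstract}

\lettrine[lines=2,nindent=.2em]{\bfseries I}{n} weight one, the shadow of a harmonic weak Maa\ss{} form carries a Galois representation, and the form itself is expected to carry units of the associated number field. In the classification of Bringmann--Kudla~\cite{BK}, and in its polyharmonic extension by Alfes-Neumann--Burban--Raum~\cite{ABR}, these forms belong to Case~IIb. Both papers realize that case by incoherent Eisenstein series, whose coefficients Kudla--Rapoport--Yang expressed by logarithms of primes~\cite{KRY}. The same Harish-Chandra module lies above every cusp form of weight one. The module alone does not determine the arithmetic of the coefficients.

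Duke and Li~\cite{DL} proposed that, above a newform, they are linear forms in logarithms of algebraic numbers from the field cut out by the projective Galois representation. For newforms induced from imaginary quadratic fields, results of this kind are due to Duke--Li, Ehlen~\cite{Eh}, and Viazovska~\cite{Vi}. Charollois and Li~\cite{CL} treated real quadratic fields. All of these proofs use that the shadow is a binary theta series. For the remaining, \emph{exotic}, newforms there is numerical evidence in~\cite{DL} and a $p$-adic analogue by Darmon--Lauder--Rotger~\cite{DLR}. To our knowledge no coefficient of positive index had been determined.

Here we settle the first exotic cases. Throughout, $f=\sum a_f(n)q^n\in S_1(M,\chi)$ is a newform with Galois representation~$\rho$. A harmonic weak Maa\ss{} form $F\in H_1(M,\chi)$ with cuspidal shadow has an expansion
\[
F(\tau)=\sum_{n\gg-\infty}c^+(n)\,q^n+\sum_{n>0}c^-(n)\,\Gamma(0,4\pi nv)\,q^{-n},\qquad v=\operatorname{Im}\tau .
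\]
Its shadow is $\xi_1F=-\sum\overline{c^-(n)}\,q^n$. Principal parts are taken at all cusps and include the constant terms. We write $M_1^!(\Qb)$ for the weakly holomorphic forms of weight one with algebraic coefficients.

\subsection*{The coefficient formula}

Let $f$ be tetrahedral or octahedral, and let $H$ be the field cut out by the projectivization of~$\rho$. We view $\mathrm{Gal}(H/\QQ)$ as a group of rotations that permutes three coordinate axes. We assume that \emph{complex conjugation preserves each axis}. This is automatic for tetrahedral~$f$. For octahedral~$f$ it means that the cubic resolvent is totally real.

Choose an axis. Let $K$ be the fixed field of its stabilizer, and $L$ the fixed field of the rotations about it. Then $K$ is a totally real cubic field and $L/K$ is quadratic, with conjugation $x\mapsto x'$. The field $L$ has exactly two real places $\sigma,\sigma'$, and they lie above one place of~$K$. The restriction of $\rho$ to $K$ is induced from a character $\psi$ of $L$ that is odd at $\sigma$ and even at~$\sigma'$. Fix a unit $\varepsilon\in L$ of infinite order with $\varepsilon\varepsilon'=1$. For an ideal $\fA$ of $L$ with $\fA^h=(x)$, put
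\begin{equation}\label{eq:log}
R=\log|\sigma(\varepsilon)|,\qquad \Log\fA=\tfrac1h\log|\sigma(x/x')|\ \in\RR/\QQ R .
\end{equation}

\begin{maintheorem}\label{thm:A}
For $f$ as above there is $F\in H_1(M,\chi)$ with $c^-(n)=-a_f(n)$, with $c^+(1)=0$, and with principal parts in $\Qb R$, that has the following property. For every prime $\ell\nmid M$ below a prime $\fL$ of degree one in~$L$,
\[
T_\ell F-a_f(\ell)F\ \in\ \big(\psi(\fL)-\psi(\fL')\big)\Log(\fL)\,f+R\,M_1^!(\Qb).
\]
In particular, $c^+(\ell)\equiv\big(\psi(\fL)-\psi(\fL')\big)\Log\fL \pmod{\Qb R}$.
\end{maintheorem}

\begin{maincorollary}\label{cor:B}
Let $F$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}[label=(\arabic*)]
\item For all $n$ in a set of natural density one, $c^+(n)$ is a $\Qb$-linear combination of numbers $\log|\sigma(u)|$ with $u\in\cO_L[1/n]^\times$.
\item The coefficients of any mock modular form with the same shadow as $F$ span a $\Qb$-vector space of infinite dimension.
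\end{enumerate}
\end{maincorollary}

\begin{mainexample}
For a tetrahedral newform of level $124$, the field $K$ is the cubic subfield of $\QQ(\zeta_{31})$. At every prime $\ell\nmid124$ with $a_f(\ell)=0$ we obtain $c^+(\ell)\equiv2\psi(\fL)\Log\fL$, where $\psi(\fL)^2=-\chi(\ell)$.
\end{mainexample}

\begin{mainremark}
We do not prove the full prediction of Duke and Li.
\begin{enumerate}[label=(\arabic*)]
\item The primes in Theorem~\ref{thm:A} have density $1/3$ in the tetrahedral case and $5/12$ in the octahedral case. For instance, at a prime inert in $K$, base change replaces $a_f(\ell)$ by $a_f(\ell)^3-3\chi(\ell)a_f(\ell)$. This polynomial is stationary at $a_f(\ell)$, and the method loses~$c^+(\ell)$.
\item Icosahedral forms and octahedral forms with complex cubic resolvent are not covered. The example of level $283$ in~\cite{DL} is of the latter kind.
\end{enumerate}
\end{mainremark}

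\subsection*{The base change}

Over $K$ the form $f$ becomes dihedral, so we would like to carry $F$ along. The Koecher principle rules out Hilbert modular forms with principal parts. We use instead the \emph{mock expansions} of Definition~\ref{def:mock}. These are possibly divergent $q$-series, which relate to a harmonic $(0,1)$-form as $\sum c^+(n)q^n$ relates to~$\db F$.

Call $F\in H_1(M,\chi)$ an \emph{eigenlift} of $f$ if its principal parts are algebraic, $c^-(n)=\gamma\,a_f(n)$ for a constant $\gamma\ne0$, and for every $p\nmid M$ there is $\dot a(p)\in\CC$ with
\begin{equation}\label{eq:eigenlift}
T_pF-a_f(p)F\in\dot a(p)\,f+M_1^!(\Qb).
\end{equation}
Call an integral ideal $\fb$ of $K$ \emph{cyclic} if $\cO_K/\fb$ is a cyclic group. If $\nu\in K$ has exactly one negative conjugate $\nu_j$, put
\[
\omega(\nu)=\db\big(\Gamma(0,4\pi|\nu_j|y_j)\big)\,q^\nu .
\]
The next theorem applies to icosahedral forms as well.

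\begin{maintheorem}\label{thm:C}
Let $f\in S_1(M,\chi)$ be a newform and $K$ a totally real cubic field unramified outside~$M$. Assume that $\rho$ stays irreducible over the Galois closure of~$K$. Fix a fractional ideal $\fc$ of $K$ and a prime $\ell\nmid M$.

Then there are a multiple $M'$ of $M$ prime to~$\ell$, an eigenlift $F$ of~$f$, a cuspidal Hilbert modular $(0,1)$-form $\alpha=\sum b^-(\nu)\,\omega(\nu)$ of weight one, and a mock expansion $\sum b^+(\nu)q^\nu$ of~$\alpha$, with the following property. Whenever $\nu\fc$ is cyclic of norm $n$ prime to~$M'$,
\[
b^+(\nu)=c^+(n)\ \text{ if }\nu\gg0,\qquad b^-(\nu)=c^-(n)\ \text{ if $\nu$ has exactly one negative conjugate}.
\]
\end{maintheorem}

The lift uses the theta series on which Mao and Rallis~\cite{MR} based their proof of cubic base change, and which goes back to Kazhdan's minimal representation~\cite{Ka}. The main new ingredient is Theorem~\ref{thm:alg}, which says that a $(0,1)$-form in this theta space has algebraic mock expansion. We extend the form to the Siegel upper half space of genus three. There the transcendental part of its expansion is a symmetric formal Fourier--Jacobi series, hence modular by a theorem of Bruinier--Raum~\cite{BR}. The idea of deducing algebraicity from automatic convergence also appears in Pollack's work on quaternionic modular forms~\cite{Po}.

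\subsection*{Structure of the paper}
Section~\ref{sec:mock} introduces mock expansions and computes them for binary theta series. Section~\ref{sec:cubic} contains the algebraicity theorem. In Section~\ref{sec:bc} we compare the cubic theta series with Poincar\'e series and prove Theorem~\ref{thm:C}. Theorem~\ref{thm:A} and Corollary~\ref{cor:B} follow in Section~\ref{sec:exotic}.

\section{Mock expansions over totally real fields}\label{sec:mock}

\subsection{Preliminaries}

In this section $K$ is any totally real field, of degree $d\ge1$. We write $\nu_j=\sigma_j(\nu)$ for the conjugates of~$\nu$, and $e(x)=\exp(2\pi ix)$. We work on $\HH^d$ and on the Siegel upper half space $\HH_3$, with variable $Z=X+iY$ and $q^T=e(\tr TZ)$.

A smooth function or differential form is \emph{modular} if it transforms with some parallel, possibly half-integral, weight under some congruence subgroup. A \emph{modular form} is in addition holomorphic, also at the cusps. A $q$-series is \emph{algebraic} if its coefficients are. A \emph{test function} on a rational vector space is a $\Qb$-valued Schwartz function on its finite adeles.

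Spaces of modular forms and of weakly holomorphic forms have algebraic bases, and rational matrices preserve algebraic forms~\cite{Sh}. The letter $\lambda$ always denotes a $\Qb$-linear map $\CC\to\Qb$ with $\lambda(1)=0$, applied to series coefficientwise. By the facts just quoted, $\lambda$ preserves these spaces and commutes with the slash action on them. A number is algebraic if and only if every $\lambda$ annihilates it.

For a periodic function $A=\sum_TA_T(Y)q^T$ and $Y_0>0$ we set
\[
\hol(A)=\sum_T\Big(\lim_{s\to\infty}A_T(sY_0)\Big)q^T ,
\]
provided the limits exist. We take $Y_0=1$ unless stated otherwise. If $A=O(e^{Cs})$ on the ray $Y=sY_0$ and $\theta$ is a modular form, then $\hol(\theta A)=\theta\hol(A)$.

\begin{lemma}\label{la:L2}
Let $\beta$ be a closed modular $(0,1)$-form with bounded pointwise Petersson norm, of weight $k>2$ on $\HH^d$ or $k>4$ on $\HH_3$. Then $\beta=\db A$, where $A$ has moderate growth and the transformation law of~$\beta$. This also holds for forms with values in a representation with finite image.
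\end{lemma}

\begin{proof}
On a torsion-free normal subgroup the quotient is complete K\"ahler. The line bundle of weight $k$ divided by the canonical bundle has curvature a positive multiple of the K\"ahler form. The $L^2$-existence theorem~\cite[Ch.~VIII]{De} gives a solution, and the one of minimal norm is equivariant. Interior estimates for $\db$ give moderate growth.
\end{proof}

\begin{definition}\label{def:mock}
Let $\alpha$ be a modular $(0,1)$-form on $\HH^d$. Let $b=\sum b(\nu)q^\nu$ be a formal series over the totally non-negative elements of a lattice in~$K$. We call $b$ a \emph{mock expansion} of $\alpha$ if for every $z_0\in\HH^d$ there are an algebraic modular form $\theta$ with $\theta(z_0)\ne0$ and a modular function $A$ of moderate growth such that
\[
\db A=\theta\alpha\qquad\text{and}\qquad\hol(A)-\theta b\ \text{ is algebraic}.
\]
\end{definition}

The pairs $(\alpha,b)$ of a given weight form a vector space over~$\Qb$. They are stable under translations by $K$, under multiplication by algebraic modular forms, and under adding an algebraic series or a modular form to~$b$.

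\begin{lemma}\label{la:unique}
Let $d>1$. If $b$ is a mock expansion of $0$, then every $\lambda(b)$ is a modular form.
\end{lemma}

\begin{proof}
Here $A$ is a modular form and $\theta\lambda(b)=\lambda(A)$. So the meromorphic function $\lambda(A)/\theta$ does not depend on $z_0$, and it is holomorphic everywhere. Now apply the Koecher principle.
\end{proof}

\subsection{Binary theta series}

Put $E(r)=4\int_0^re^{-4\pi s^2}ds$. For real $r$ we have $|E(r)-\sgn r|\le e^{-4\pi r^2}$.

Let $(V,Q)$ be a binary quadratic space over $K$ that is indefinite at $\sigma_1$ and positive definite at the other places. Write $\sigma_1Q(v)=v^+v^-$ with real linear forms $v^\pm$, and put $r_t(v)=\frac12\sqrt{y_1}\,(e^tv^+-e^{-t}v^-)$. For a test function $\Phi$ define
\[
\eta_t(\Phi)=\sum_{v\in V}\Phi(v)\,\db E(r_t(v))\,q^{Q(v)},\qquad
\zeta_t(\Phi)=\sum_{v\in V}\Phi(v)\,\partial_tE(r_t(v))\,q^{Q(v)} .
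\]
These are Siegel theta series with a linear polynomial. They are modular of weight one and of moderate growth, $\SL_2(K)$ acts on them through the Weil representation on~$\Phi$, and $\db\zeta_t=\partial_t\eta_t$. The integral $\int_{t'}^t\zeta_s\,ds$ is an indefinite theta series in the sense of Zwegers~\cite{Zw}. Its image under $\hol$ is the algebraic series $\sum\Phi(v)(\sgn r_t-\sgn r_{t'})q^{Q(v)}$.

Suppose that the negative line belonging to $t$ is defined over~$K$. Then $\eta_t(\Phi)$ is a sum of products of holomorphic unary theta series and forms
\[
u(\varphi)=\sum_{x\in K}\varphi(x)\,\db E\big(x_1\sqrt{|\delta_1|y_1}\big)\,q^{\delta x^2},
\]
where $\delta\in K$ is negative at $\sigma_1$ only.

\begin{lemma}\label{la:unary}
The series $0$ is a mock expansion of $u(\varphi)$. The functions $A$ in Definition~\ref{def:mock} can be chosen so that $\hol(A|g)$ is algebraic for all $g\in\SL_2(K)$.
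\end{lemma}

\begin{proof}
Take $V=K^2$ with $Q(x,x')=x^2+\delta x'^2$. Choose $e'=(1,\epsilon)$ with $\epsilon\neq0$ and $n=Q(e')\gg0$, and note that $n_1<1$. Let $t$ and $t'$ belong to the negative lines $0\oplus K$ and $e'^\perp$, and put $Z(\Phi)=\int_{t'}^t\zeta_s(\Phi)\,ds$. For $w\in K$ let $\Phi^w(x,x')=e(\tr wx)\Phi(x,x')$.

Choose finitely many test functions $\varphi'_i$ on $Ke'$ and $\varphi''_k$ on $e'^\perp$ with two properties. First, the span of the $\Phi_{ik}=\varphi_i'\otimes\varphi''_k$ contains $\varphi_0(x)\varphi(x')$ for some $\varphi_0\ne0$. Second, the Jacobi theta series
\[
\theta_i(z,w)=\sum_x\varphi'_i(xe')\,e(\tr wx)\,q^{nx^2}
\]
have no common zero $w\in\CC^d$ at $z=z_0$. The latter is possible by Lefschetz's theorem on theta functions.

Let $S$ be the span of all the functions $\Phi_{ik}(x,\cdot)$. It is finite dimensional and contains~$\varphi$. For a linear form $p$ on $S$ put
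\[
\Theta_{ik}(z,w)\,p=\sum_xp\big(\Phi_{ik}(x,\cdot)\big)\,e(\tr wx)\,q^{x^2}.
\]
With a suitable orientation, $\eta_t(\Phi_{ik}^w)=\Theta_{ik}u$. On the other hand, $\eta_{t'}(\Phi^w_{ik})$ is $\theta_i$ times a form independent of~$i$. Hence for $w\in K$
\begin{equation}\label{eq:system}
(\theta_j\Theta_{ik}-\theta_i\Theta_{jk})\,u=\db\big(\theta_jZ(\Phi^w_{ik})-\theta_iZ(\Phi^w_{jk})\big).
\end{equation}

We claim that this linear system for $u$ has full rank at~$z_0$. If $p$ lies in its kernel, then $\Theta_{ik}p=\theta_is_k$ with entire functions $s_k(w)$. Quasi-periodicity gives
\[
|s_k(w)|\ll\exp\Big(\sum_j\frac{\pi}{2y_j}\big(1-n_j^{-1}\big)(\operatorname{Im}w_j)^2\Big).
\]
Since $n_1<1$, Liouville's theorem in $w_1$ yields $s_k=0$. Then all Fourier coefficients of $\Theta_{ik}p$ vanish, so $p=0$.

The coefficients of~\eqref{eq:system} are algebraic modular forms. By Cramer's rule, a maximal minor $\theta$ with $\theta(z_0)\ne0$ satisfies $\theta u(\varphi)=\db A$, where $A$ is a combination of series $Z(\Phi)$ with algebraic modular forms as coefficients.
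\end{proof}

Now let $L/K$ be a quadratic extension whose only real places $\sigma,\sigma'$ lie above~$\sigma_1$. Let $\psi$ be a ray class character of $L$ that is odd at $\sigma$ and even at~$\sigma'$. With the notation~\eqref{eq:log}, put
\[
a_\psi(\fb)=\sum_{N_{L/K}\fA=\fb}\psi(\fA),\qquad \dot a_\psi(\fb)=\sum_{N_{L/K}\fA=\fb}\psi(\fA)\Log\fA ,
\]
where $\fA$ runs over integral ideals. The next proof is the deformation argument of Charollois--Li~\cite{CL}, carried out over~$K$.

\begin{proposition}\label{prop:log}
Let $\fc$ be a fractional ideal of $K$ and $\Xi\subset\fc^{-1}$ a coset of a lattice. Then
\[
-\frac1R\sum_{\substack{\nu\in\Xi\\ \nu_1<0<\nu_2,\dots,\nu_d}}a_\psi(\nu\fc)\,\omega(\nu)
\qquad\text{has the mock expansion}\qquad
\frac1R\sum_{\substack{\nu\in\Xi\\ \nu\gg0}}\dot a_\psi(\nu\fc)\,q^\nu .
\]
\end{proposition}

\begin{proof}
Consider the pairs $(\fA,\nu)$ of a fractional ideal and a number with $N_{L/K}\fA=\nu\fc$ and $\nu_2,\dots,\nu_d>0$. The group $L^\times$ acts on them with finitely many orbits, and we treat one orbit at a time. Choose a representative $(\fA_0,\mu)$ with $\mu\gg0$. Take $V=L$ and $Q(v)=\mu vv'$, with $v^+=\sqrt{\mu_1}\,\sigma(v)$ and $v^-=\sqrt{\mu_1}\,\sigma'(v)$.

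Put $\Phi(v)=\psi(v\fA_0)\sgn\sigma(v)$ if $v\fA_0$ is integral and $Q(v)\in\Xi$, and $\Phi(v)=0$ otherwise. This test function is invariant under a power $\varepsilon_1$ of $\varepsilon$ with $\sigma(\varepsilon_1)=e^l>1$. The function $B=\int_0^lt\,\zeta_t\,dt$ satisfies $\db B=l\eta_0-\int_0^l\eta_t\,dt$. With $\nu=Q(v)$ we have
\[
\int_\RR\partial_{y_1}E(r_t(v))\,dt=\begin{cases}\sgn\sigma(v)\;y_1^{-1}e^{-4\pi|\nu_1|y_1},&\nu_1<0,\\ 0,&\nu_1>0.\end{cases}
\]
Unfolding therefore gives
\[
\db B=l\eta_0+\sum_{v\bmod\varepsilon_1,\ \nu_1<0}\Phi(v)\sgn\sigma(v)\,\omega(\nu).
\]
For $\nu_1>0$ the function $r_t(v)$ changes sign at $t=-\frac12\log|\sigma(v/v')|$. Hence, modulo $R$ times algebraic series,
\[
\hol(B)\equiv-\sum_{v\bmod\varepsilon_1,\ \nu\gg0}\Phi(v)\sgn\sigma(v)\,\log|\sigma(v/v')|\;q^{\nu}.
\]
By Lemma~\ref{la:unary}, $\eta_0$ has mock expansion~$0$, and $l/R$ is rational. This proves the claim for our orbit with $\Log\fA-\Log\fA_0$ in place of $\Log\fA$. The term with $\Log\fA_0$ is a multiple of the modular form $\int_0^l\zeta_t\,dt$ and may be dropped.
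\end{proof}

\section{Theta series attached to cubic norm forms}\label{sec:cubic}

\subsection{Definition and modularity}

From now on $K$ is a totally real cubic field. Let $J$ be $K$ or $\Sym_3(\QQ)$. We view $K\otimes\RR$ as the diagonal matrices. Write $N$ for the determinant, $x^\#$ for the adjugate, and $(x,y)=\tr xy$. For $(a,x)\in\RR\oplus J_\RR$ put
\[
\Omega=(x^\#,Z)+a(x,Z^\#)+a^2N(Z),\qquad r=\frac{(x+aX,Y^\#)+iaN(Y)}{2\sqrt{N(Y)}},
\]
so that $a\Omega=N(x+aZ)-N(x)$. Define the closed $(0,1)$-form
\[
\kappa(a,x;Z)=e(-\Omega)\,\db E(r)=4\,e(-\Omega)\,e^{-4\pi r^2}\,\db r .
\]
Error functions of such complex linear forms also occur in Kopp's theta functions~\cite{Ko}. For $B\in J_\RR$ and $\det g>0$, with $g$ diagonal if $J=K$, we have
\begin{equation}\label{eq:parabolic}
\begin{aligned}
\kappa(a,x;Z+B)&=e(-\Omega(a,x;B))\,\kappa(a,x+aB;Z),\\
\kappa(a,x;gZg^{\mathrm t})&=\kappa\big(\det(g)\,a,\ \det(g)\,g^{-1}xg^{-\mathrm t};Z\big).
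\end{aligned}
\end{equation}
At $Z=i$ one computes
\begin{equation}\label{eq:base}
\kappa(a,x;i)=\tfrac i2\,e^{-\pi(a^2+(x,x))}\,\big((\tr x-ia)1-2x,\ d\bar Z\big).
\end{equation}
Thus $\kappa$ is a linear form times a Gaussian of absolute value
\begin{equation}\label{eq:size}
\exp\Big(-\pi N(Y)\big(a^2+\tr\big((x+aX)Y^{-1}\big)^2\big)\Big).
\end{equation}
For $t\in\QQ_{>0}$ and a test function $\varphi$ on $\QQ\oplus J$ we set
\[
\vartheta_t(\varphi)=\sum_{a,x}\varphi(a,x)\,\kappa(\sqrt t\,a,\sqrt t\,x;Z).
\]

\begin{lemma}\label{la:modular}
The form $\vartheta_t(\varphi)$ is modular of weight $k=1$ if $J=K$, and of weight $k=3/2$ if $J=\Sym_3(\QQ)$. Rational elements act on it through the Weil representation on test functions.
\end{lemma}

\begin{proof}
The groups $\SL_2(K)$ and $\mathrm{Sp}_6(\QQ)$ have symplectic representations on $\QQ\oplus J\oplus J\oplus\QQ$, of dimension $8$ and $14$. We restrict the Weil representation to them and use the Schr\"odinger model on $\QQ\oplus J$, as in~\cite{Ka,MR}. The Siegel parabolic acts by the substitutions~\eqref{eq:parabolic}, with normalizing factor $\det(g)^k$. Write $x_j$ and $x_{ij}$ for the diagonal and off-diagonal entries of~$x$. The group $\SL_2$ of the first diagonal variable acts in a mixed model: linearly on $(a,x_1)$, trivially on $(x_{12},x_{13})$, and by the Weil representation of $x_{23}^2-x_2x_3$ on the other coordinates.

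It suffices to show that $\kappa$ is equivariant under the real group. By~\eqref{eq:parabolic} and symmetry, only the rotations in the first variable at $Z=i$ remain to be checked. Under them the Gaussian in~\eqref{eq:base} has weight $k-1$. The factors $x_1+ia$ and $x_2+x_3$ have weight $-1$. The factors $x_{12}$ and $x_{13}$ have weight~$0$. The factors $x_1-ia$, $x_2-x_3$, and $x_{23}$ have weight~$1$. So the coefficient of $d\bar Z_{11}$ has weight $k-2$, those of $d\bar Z_{12}$ and $d\bar Z_{13}$ have weight $k-1$, and all others have weight~$k$. This is the required transformation law.
\end{proof}

We record three consequences for $J=K$. First, $\vartheta_t(\varphi)$ and its derivatives decrease rapidly at all cusps, by~\eqref{eq:size} and $\kappa(0,0;Z)=0$. Second, the three Casimir operators agree on it, because each factor $\SL_2(\RR)$ forms a dual pair $(\SL_2,\mathrm O(2,2))$ with the other two. Third, let $w$ be the inversion $z_1\mapsto-1/z_1$, acting in weight one. The mixed model gives, for $A>0$,
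\begin{equation}\label{eq:inversion}
\int_{\RR^2}\kappa\big(A,(0,x_2,x_3)\big)\,e\Big(-\frac{\nu_2x_2+\nu_3x_3}A\Big)dx_2\,dx_3=-\kappa\Big(0,\big(-A,\tfrac{\nu_3}A,\tfrac{\nu_2}A\big)\Big)\Big|w .
\end{equation}
The sign can be read off from~\eqref{eq:base}.

\subsection{Algebraicity}

\begin{theorem}\label{thm:alg}
Let $\varphi$ be a test function on $\QQ\oplus K$ that vanishes for $a=0$. Then $0$ is a mock expansion of $\vartheta_t(\varphi)$.
\end{theorem}

Until the proof of this theorem we take $J=\Sym_3(\QQ)$ and fix $t$ and~$\lambda$. By a \emph{primitive} we mean a modular function $A$ on $\HH_3$ of moderate growth with $\db A=\theta\,\vartheta_t(\varphi)$, for some algebraic modular form $\theta$ and some test function~$\varphi$. Rational translates of primitives are primitives.

\begin{lemma}\label{la:ray}
Let $A$ be a primitive and $Y_0>0$.
\begin{enumerate}[label=(\roman*)]
\item The series $\hol(A)$ along $Y_0$ exists. On each hyperplane $(T,Y_0)=m$ it has finite support, and $A_T(sY_0)$ converges to it in~$\ell^1$.
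\item The series $\delta(A)=\lambda(\hol A)$ is independent of $Y_0$ and supported on $T\ge0$. If $\varphi$ vanishes for $a=0$, the same holds for $\hol(A)$.
\item We have $\delta(A|g)=\delta(A)|g$ for rational $g$ in the Siegel parabolic.
\end{enumerate}
\end{lemma}

\begin{proof}
The quadratic form $-(x^\#,Y_0)$ is positive definite on the hyperplane $(x,Y_0^\#)=0$. So there is a narrow open convex cone $\mathcal C\ni Y_0$ such that $-(x^\#,Y)\ge c|Y||x|^2$ whenever $Y\in\mathcal C$ and $(x,Y_1^\#)=0$ for some $Y_1\in\mathcal C$. Together with~\eqref{eq:size}, this shows that
\[
I=\sum_x\varphi(0,x)\,\big(E(\sqrt t\,r)-\sgn(x,Y_0^\#)\big)\,q^{-tx^\#}
\]
converges and is bounded for $Y\in\mathcal C$ with $|Y|\ge1$. The form $\db I$ is the part $a=0$ of $\vartheta_t(\varphi)$.

By~\eqref{eq:size}, $\db(A-\theta I)$ and all its derivatives are $O(e^{-c|Y|^3})$ in~$\mathcal C$. Hence $(A-\theta I)_T$ tends to a limit $h_T$ as $Y\to\infty$ in~$\mathcal C$. Along $Y_0$ the error tends to zero in $\ell^1$ on each hyperplane $(T,Y_0)=m$. Moderate growth forces $h_T=0$ unless $(T,Y)\ge0$ on~$\mathcal C$, which leaves finitely many $T$ on such a hyperplane.

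By dominated convergence, the coefficients of $\theta I$ tend to zero along~$Y_0$, again in~$\ell^1$. This proves~(i). Along another ray $Y_1\in\mathcal C$ they tend to the coefficients of
\[
\theta\sum_x\varphi(0,x)\big(\sgn(x,Y_1^\#)-\sgn(x,Y_0^\#)\big)q^{-tx^\#}.
\]
By the choice of $\mathcal C$ these are finite sums, hence algebraic. So $\delta(A)$ is locally constant in $Y_0$, and therefore constant. It vanishes at $T$ if $(T,Y_0)<0$ for some~$Y_0$. If $\varphi$ vanishes for $a=0$, then $I=0$. This proves~(ii), and (iii) follows from~(ii).
\end{proof}

Restrict $\delta(A)$ to $Z=\mathrm{diag}(z,Z')\in\HH\times\HH_2$, and let $\delta_{T'}(A)$ be the coefficient of $e(\tr T'Z')$. It is a formal series in $q=e(z)$.

\begin{lemma}\label{la:restrict}
The series $\delta_{T'}(A)$ converges on $\HH$, and $\delta_{T'}(A|g)=\delta_{T'}(A)|g$ for $g\in\Mp_2(\ZZ)$ acting on the variable~$z$.
\end{lemma}

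\begin{proof}
Let $A_{T'}(z,s)$ be the coefficient of $e(\tr T'Z')$ in $A(\mathrm{diag}(z,Z'))$ at $Y=\mathrm{diag}(v,s,s)$. It is modular in~$z$. Let $x'$ be the lower right $2\times2$ block of~$x$, and put $p=\tr x'$. For $a=0$ we have
\[
r=\frac{sx_1+vp}{2\sqrt v}.
\]
The upper left entry of $-x^\#$ is $-\det x'$. This is $-p^2/4$ plus a positive definite form in the traceless part of~$x'$. The lower right block of $-x^\#$ has trace $x_{12}^2+x_{13}^2-x_1p$. Therefore the terms with $a=0$ contribute
\[
\sum_xc_x(z)\,\db E(\sqrt t\,r)\,q^{-t\det x'}
\]
to the $T'$-th coefficient of $\theta\vartheta_t(\varphi)$. Here $c_x$ is $\varphi(0,x)$ times a coefficient of $\theta(\mathrm{diag}(z,Z'))$. It is an algebraic modular form of polynomial size in~$x$, and it vanishes unless
\begin{equation}\label{eq:range}
x_{12}^2+x_{13}^2-x_1p\le C .
\end{equation}
The terms with $a\ne0$ contribute $O(e^{-cvs^2+Cs})$, for $v$ bounded below.

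Consider
\[
D(z,s)=\sum_{x_1\ne0}c_x(z)\,\big(E(\sqrt t\,r)-\sgn x_1\big)\,q^{-t\det x'}.
\]
If $x_1p\ge0$, the bracket is at most $\exp(-\pi t(s^2x_1^2/v+vp^2))$ in absolute value. If $x_1p<0$, then~\eqref{eq:range} leaves finitely many values of $(x_1,x_{12},x_{13},p)$. So $D$ converges, and it tends to zero with its derivatives as $s\to\infty$. Moreover $D(z,v)=O(e^{Cv})$, and $\hol(D(z,v))$ exists and is algebraic.

Integrating in $s$, we see that $B(z)=\lim_{s\to\infty}A_{T'}(z,s)$ exists and that
\[
A_{T'}(z,s)=B(z)+D(z,s)+O(e^{-cvs^2+Cs}).
\]
The function $B$ is modular. Setting $s=v$ and using Lemma~\ref{la:ray}(i), we get $B=O(e^{Cv})$ and $\lambda(\hol B)=\delta_{T'}(A)$. The same statements hold for $B|g$, which is the function attached to~$A|g$.

Only the terms with $x_1=0$ survive in~$\db B$. For these, $r=p\sqrt v/2$, and $(x_{12},x_{13})$ is bounded by~\eqref{eq:range}. So $\db B$ is a finite sum of products of algebraic modular forms and unary series $u$ over~$\QQ$. Given $z_0$, Lemma~\ref{la:unary} provides an algebraic modular form $\theta_1$ with $\theta_1(z_0)\ne0$ and a function $A_1$ with $\db A_1=\theta_1\db B$, such that all $\hol(A_1|g)$ are algebraic. Then $G=\theta_1B-A_1$ is weakly holomorphic, and
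\[
(\theta_1|g)\;\delta_{T'}(A|g)=\lambda(G|g)=\lambda(G)|g .
\]
Since $z_0$ is arbitrary, $\lambda(G)/\theta_1$ is holomorphic on~$\HH$. The lemma follows.
\end{proof}

We now use the theorem of Bruinier--Raum~\cite{BR}, in genus three and cogenus two. It concerns formal series $\sum_{T\ge0}c(T)q^T$ of half-integral weight, with values in a representation of $\Mp_6(\ZZ)$ with finite image. Suppose that such a series has the $\GL_3(\ZZ)$-symmetry of a Siegel modular form, and that its Fourier--Jacobi coefficients are Jacobi forms of this weight and type. Then it is a Siegel modular form.

\begin{proposition}\label{prop:siegel}
Let $\theta$ be an algebraic cusp form for $\mathrm{Sp}_6(\ZZ)$ of weight at least four, and let $\varphi$ be a test function. Then $\theta\vartheta_t(\varphi)$ has a primitive $A$ for which $\hol(A)$ is algebraic.
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the finite dimensional representation of $\Mp_6(\ZZ)$ generated by~$\varphi$. The form $\theta\vartheta_t$ takes values in the dual of~$\mathcal V$ and has bounded norm. Lemma~\ref{la:L2} gives an equivariant primitive~$A$. By Lemma~\ref{la:ray}, $\delta(A)$ is symmetric and supported on $T\ge0$.

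Let $\phi_{T'}(A)(z,w)$, with $w\in\CC^2$, be its formal Fourier--Jacobi coefficient of index~$T'$. By symmetry and support it is a finite sum $\sum h_\mu(z)\theta_\mu(z,w)$. Here the $h_\mu$ are formal series, and the $\theta_\mu$ are Jacobi theta functions that are linearly independent in $w$ for each~$z$. For $h$ in the rational Heisenberg group, Lemma~\ref{la:ray}(iii) gives
\[
\big(\phi_{T'}(A)|h\big)(z,0)=\delta_{T'}(A|h).
\]
By Lemma~\ref{la:restrict}, the specializations at all $w\in\QQ^2$ converge on $\HH$. Hence so do the~$h_\mu$.

Let $g\in\Mp_2(\ZZ)$ and write $gh=h'g$. At $w=0$, Lemma~\ref{la:restrict} gives
\[
\phi_{T'}(A)|gh=\delta_{T'}(A|h')|g=\delta_{T'}(A|gh)=\phi_{T'}(A|g)|h .
\]
As $h$ is arbitrary, $\phi_{T'}(A)|g=\phi_{T'}(A|g)$. So $\phi_{T'}(A)$ is a Jacobi form, and $\delta(A)$ is a modular form by~\cite{BR}.

As $\lambda$ varies, the algebraic forms $\lambda(\hol A)$ span a finite dimensional space. Choose finitely many Fourier coefficients that are coordinates on it. Subtract from $A$ the element of its complexification that makes these coefficients of $\hol(A)$ vanish. Then $\lambda(\hol A)=0$ for all~$\lambda$.
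\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Choose a basis $(\omega_i)$ of $K$ such that $g=(\sigma_j(\omega_i))_{ij}$ has positive determinant. We use the modular embedding $z\mapsto g\,\mathrm{diag}(z)\,g^{\mathrm t}$, which sends our ray to that of the rational matrix $Y_0=gg^{\mathrm t}$. We have $g^{-1}\Sym_3(\QQ)g^{-\mathrm t}=K\oplus K^\perp$, where $K^\perp$ consists of matrices with zero diagonal. Let $\varphi^\perp$ be a test function on $K^\perp$. By~\eqref{eq:parabolic}, the Siegel series $\vartheta_{t/\det Y_0}(\varphi\otimes\varphi^\perp)$ pulls back to $\theta^\perp\vartheta_t(\varphi)$, where
\[
\theta^\perp=\sum_{x\in K^\perp}\varphi^\perp(x)\,e\big(t(x_{23}^2z_1+x_{13}^2z_2+x_{12}^2z_3)\big)
\]
is an algebraic modular form of weight $1/2$. Given $z_0$, choose $\varphi^\perp$ and the cusp form $\theta$ such that $\theta\theta^\perp$ does not vanish there. Now pull back the primitive of Proposition~\ref{prop:siegel}. By Lemma~\ref{la:ray}(i), the operation $\hol$ commutes with this pullback.
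\end{proof}

\section{From harmonic Maa\ss{} forms to Hilbert modular forms}\label{sec:bc}

We work under the hypotheses of Theorem~\ref{thm:C}. Let $D_K$ be the discriminant of~$K$, let $\chi_K=\big(\frac{D_K}{\cdot}\big)$, and let $S(m,n;c)$ be the Kloosterman sum. A bar over an integer denotes its inverse modulo~$c$.

\subsection{Exponential sums}

The following identity is a form of the fundamental lemma of Mao--Rallis~\cite{MR}; compare also Duke--Iwaniec~\cite{DI}.

\begin{lemma}\label{la:sum}
Let $\fb$ be a cyclic ideal, $n=\pm N(\fb)$, and $c\ge1$ prime to~$M$. Then
\[
\sum_{x\in\fb/c\fb}e\Big(\frac{MN(x)/n+\tr x}{c}\Big)=c\,\chi_K(c)\,S(n,-\overline M;c).
\]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem we may take $c=p^k>1$, with $e(\cdot/c)$ replaced by any primitive additive character $\varpi$ modulo~$c$.

Suppose that $p$ is not inert. Then $K_p=\QQ_p\times K'$ and $\fb_p=n\ZZ_p\times\cO_{K'}$, with $K'$ an unramified quadratic algebra. For $x=(ny,x')$ the phase is $MyN(x')+ny+\tr x'$. If $p\mid y$, the sum over $x'$ vanishes. Otherwise, completing the square shows that it equals $c\chi_K(c)\,\varpi(-\overline{My})$. The claim follows.

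Suppose that $p$ is inert, so that $p\nmid n$ and $\chi_K(p)=1$. We have to show, for units~$m$, that
\[
\sum_x\varpi(mN(x)+\tr x)=c\sum_{y\text{ unit}}\varpi(y-\overline{my}).
\]
On the left, the non-units contribute $1$ if $k=1$ and $0$ otherwise. Multiply by a multiplicative character $\mu(m)$ and sum over~$m$. In terms of Gauss sums, the units on the left give $G(\mu)\,G_K(\bar\mu\circ N)$, and the right side gives $c\,\mu(-1)\,G(\bar\mu)^2$. For primitive $\mu$ these agree, by $G(\mu)G(\bar\mu)=c\mu(-1)$ and the Hasse--Davenport relation $G_K(\bar\mu\circ N)=G(\bar\mu)^3$. For $k>1$ that relation is the inductivity of local constants~\cite{Ta}. For imprimitive $\mu$, both full sums equal $0$ if $k>1$, and both equal $p$ if $k=1$.
\end{proof}

\subsection{Poincar\'e series}

In one variable and in weight one, let $\Delta=\db\db^*+\db^*\db$, and put $\cG_s=\db^*(\Delta+s)^{-1}$ for $s>0$. This operator is given by an invariant kernel, which decays at any prescribed exponential rate once $s$ is large. For a $(0,1)$-form $\beta=\beta_0\,d\bar z$ and a function $g$ of opposite frequencies in $\operatorname{Re}z$, put $[\beta,g]=-2i\int_0^\infty\beta_0\,g\,dy$. Both $\db$ and $\db^*$ are antisymmetric for this pairing, the latter because $\db^*\beta$ is a multiple of $y\,\partial_z(y\beta_0)$. Hence
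\begin{equation}\label{eq:anti}
[\beta,\cG_s\beta']=-[\beta',\cG_s\beta].
\end{equation}

Let $\varrho$ be a smooth function with $\varrho(v)=0$ for $v\le1$ and $\varrho(v)=1$ for $v\ge2$. Put $g=\varrho(v)q^{-1}$ and $g_s=g-\cG_s\db g$. The Poincar\'e series
\[
P(g)(\tau)=\sum_{c\ge1}\ \sum_{(d,c)=1}\frac{\chi(c)}{c\tau+d}\;g\Big(\frac{\overline{Md}}c-\frac1{Mc(c\tau+d)}\Big)
\]
has weight one, level $M$, and character~$\chi$. It has a simple pole at the cusp $0$ and vanishes near the other cusps. For large $s$, the series $P(g_s)$ converges absolutely and equals $P(g)-\cG_s\db P(g)$. Its coefficient of $q^n$ is
\begin{equation}\label{eq:poincare}
P(g_s)_n(v)=\sum_{c\ge1}\frac{\chi(c)}c\,S(n,-\overline M;c)\int_{\operatorname{Im}\tau=v}g_s\Big(\frac{-1}{Mc^2\tau}\Big)e(-n\tau)\frac{d\tau}\tau .
\end{equation}

Let $f_1$ be an eigenform in $M_1(M,\chi)$ whose eigenvalues agree with those of $f$ at almost all primes that have a factor of degree one in~$K$. By Chebotarev's theorem, its Galois representation agrees with $\rho$ over~$K$. Since $\rho$ is irreducible over the Galois closure of $K$, it is the twist of $\rho$ by a character that is trivial over~$K$. This character has order dividing three, and its square is trivial because the determinants agree. So $f_1$ is a multiple of~$f$.

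Hence there is a polynomial $\cT_1$ over $\Qb$ in Hecke operators at such primes $p\nmid\ell M$ that fixes $f$ and annihilates all other eigenforms in $M_1(M,\chi)$. Let $M'$ be the product of $M$ and the primes that occur. We can write
\[
\cT=\cT_1^2=\sum_\fa t_\fa\,T_{N(\fa)},\qquad t_\fa\in\Qb,
\]
with cyclic ideals $\fa$ supported above these primes. For $s>0$ put $F_s=\cT\big(P(g)-\cG_s\db P(g)\big)$.

\begin{lemma}\label{la:eigenlift}
There is an eigenlift $F$ of $f$ such that $F_s-F\to0$ in $L^2$ as $s\to0$.
\end{lemma}

\begin{proof}
The operator $\cG_s$ vanishes on the kernel of~$\Delta$, and the rest of the discrete spectrum is bounded away from zero. On the Eisenstein spectrum with parameter~$it$, it has size $O(|t|^{-1})$, uniformly in~$s$. There $\cT_1$ has size $O(|t|)$, since it annihilates the holomorphic Eisenstein series. So $\cT_1\cG_s\db P(g)$ converges in~$L^2$. Let $F_1$ be $\cT_1P(g)$ minus this limit.

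Then $\db F_1$ is $\cT_1$ applied to the harmonic projection of $\db P(g)$. So $F_1$ is harmonic, with algebraic principal parts and with $c^-(n)=\gamma a_f(n)$. By Stokes' theorem, $\gamma$ is a nonzero multiple of the first coefficient of $\sum\overline{a_f(n)}q^n$ at the cusp~$0$. That coefficient is nonzero for a newform.

The form $(T_p-a_f(p))F_1$ is weakly holomorphic with algebraic principal parts, so it lies in $M_1^!(\Qb)+S_1(M,\chi)$. Therefore $F=\cT_1F_1$ satisfies~\eqref{eq:eigenlift}.
\end{proof}

\subsection{Comparison of Fourier coefficients}

Let $\varphi_\fa(a,x)=\chi(a)\chi_K(a)$ on $\ZZ\oplus\fa\fc$, extended by zero. It is odd and vanishes for $a=0$. Put
\[
\vartheta=-\tfrac14M\sqrt{D_K}\,\sum_\fa t_\fa\,\vartheta_{M/N(\fa\fc)}(\varphi_\fa).
\]
By Theorem~\ref{thm:alg}, $\vartheta$ has mock expansion~$0$. We call $\nu$ \emph{good} if $\nu\fc$ is cyclic of norm prime to~$M'$. We write $\vartheta^{\nu}$ for the $\nu$-th term of the Fourier series of~$\vartheta$, and $q_j=e(z_j)$. Brackets refer to the variable $z_1$ and to the component of~$d\bar z_1$.

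\begin{proposition}\label{prop:compare}
Let $\nu$ be good with $\nu_1>0$, and put $n=N(\nu)N(\fc)$. If $y_2y_3$ is large, then for all large~$s$
\begin{equation}\label{eq:compare}
\big[\vartheta^\nu,g_s(\nu_1z_1)\big]=\tfrac12\,q_2^{\nu_2}q_3^{\nu_3}\int_0^\infty F_{s,n}(v)\;dE\big(r(\nu_1N(\fc)v)\big),
\end{equation}
where
\[
r(u)=\frac{u(\nu_2y_2+\nu_3y_3)-y_2y_3}{2\sqrt{uy_2y_3}} .
\]
\end{proposition}

\begin{proof}
Fix $\fa$, and put $t=M/N(\fa\fc)$ and $m=nN(\fa)$. For $a\ge1$ let $A=\sqrt t\,a$. By~\eqref{eq:parabolic},
\[
\kappa(A,\sqrt t\,x;z)=e(tN(x)/a)\,\kappa(A,0;z+x/a).
\]
We apply Poisson summation to $x$ in each class modulo $a\fa\fc$, and then Lemma~\ref{la:sum} to the ideal $\nu\fa\fc$. This gives
\[
\vartheta_t(\varphi_\fa)^\nu=\frac2{\sqrt{D_K}\,N(\fa\fc)}\sum_{a\ge1}a\chi(a)\,S(m,-\overline M;a)\;k_A,
\]
where $k_A=\int_{\RR^3}\kappa(A,0;z+X)\,e(-\tr\nu X)\,dX$.

By~\eqref{eq:inversion}, the integral over $X_2$ and $X_3$ equals
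\[
-A^{-2}q_2^{\nu_2}q_3^{\nu_3}\,\Big(e\big(-\nu_2\nu_3z_1/A^2\big)\,\db E\big(r(y_1/A^2)\big)\Big)\Big|w .
\]
In $[k_A,g_s(\nu_1z_1)]$, the integrals over $X_1$ and $y_1$ combine to an integral over~$\HH$. We move $w$ to the second factor and substitute $z_1=\nu_1Ma^2\tau$. The result is
\[
-A^{-2}q_2^{\nu_2}q_3^{\nu_3}\int_0^\infty\Big(\int_{\operatorname{Im}\tau=v}g_s\Big(\frac{-1}{Ma^2\tau}\Big)e(-m\tau)\frac{d\tau}\tau\Big)\,dE\big(r(\nu_1N(\fa\fc)v)\big).
\]
For $u=\nu_1N(\fa\fc)v$ we have $mv=\nu_2\nu_3u$, and
\begin{equation}\label{eq:weight}
e^{2\pi\nu_2\nu_3u-4\pi r(u)^2}\ll_{y_2,y_3}\exp\Big(-\pi u\,\frac{\nu_2^2y_2^2+\nu_3^2y_3^2}{y_2y_3}-\frac{\pi y_2y_3}u\Big).
\end{equation}
The series $P(g_s)$, summed in absolute value, is $O(e^{C/v})$. So all sums and integrals converge absolutely when $y_2y_3$ is large. Summing over $a$ and comparing with~\eqref{eq:poincare}, we obtain
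\[
\big[\vartheta_t(\varphi_\fa)^\nu,g_s(\nu_1z_1)\big]=\frac{-2\,q_2^{\nu_2}q_3^{\nu_3}}{M\sqrt{D_K}}\int_0^\infty P(g_s)_m(v)\,dE\big(r(\nu_1N(\fa\fc)v)\big).
\]
Since $n$ is prime to $N(\fa)$, the function $P(g_s)_m(v/N(\fa))$ is the $n$-th coefficient of $T_{N(\fa)}P(g_s)$. It remains to sum over~$\fa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\Delta_j$ be the Laplace operator in~$z_j$, and let $B_s=\cG_s\vartheta$, with $\cG_s$ acting in~$z_1$. Since $\vartheta$ is closed, $\db B_s=\Delta_1(\Delta_1+s)^{-1}\vartheta$. As $s\to0$ this tends to $\vartheta+\alpha$, where $-\alpha$ is the $L^2$-projection of $\vartheta$ to the kernel of~$\Delta_1$. The convergence holds with all derivatives, because the resolvent commutes with the group action. The Casimir operators agree on~$\vartheta$, so all $\Delta_j$ annihilate~$\alpha$. Being harmonic and square integrable of weight one, $\alpha$ is a cusp form $\sum b^-(\nu)\omega(\nu)$.

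A Hilbert modular threefold is the complement of finitely many points in a compact normal space. By Andreotti--Grauert~\cite{AG}, its first cohomology with values in a line bundle is finite dimensional. So $\db$ has closed range on smooth modular functions of a fixed neat level. By the open mapping theorem and the Koecher principle, there are modular forms $h_s$ of this level such that, along a sequence $s\to0$,
\[
B_s-h_s\longrightarrow B\ \text{ in }C^\infty,\qquad \db B=\vartheta+\alpha .
\]

The function $B$ has moderate growth. To see this, apply Lemma~\ref{la:L2} and the Koecher principle to $\theta\db B$, where $\theta$ has large weight and does not vanish at the cusps. By~\eqref{eq:size}, $\vartheta=O(e^{-cy_1y_2y_3})$ for $y_j\ge1$. Hence $B_\nu(y)$ has a limit as all $y_j\to\infty$. By moderate growth this limit is zero unless $\nu$ is totally non-negative. So $\hol(B)$ is a mock expansion of $\vartheta+\alpha$, and therefore of~$\alpha$.

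Let $\nu$ be good with $\nu_1>0$. By~\eqref{eq:anti}, the left side of~\eqref{eq:compare} equals
\[
\big[\vartheta^\nu,g(\nu_1z_1)\big]+q_2^{\nu_2}q_3^{\nu_3}\int_0^\infty B_{s,\nu}(y)\,d\varrho(\nu_1y_1).
\]
This expression is real analytic in $s>0$. So is the right side of~\eqref{eq:compare}, since by~\eqref{eq:weight} it depends continuously on $F_s-\cT P(g)\in L^2$. Hence the two agree for all $s>0$. The component of $d\bar z_1$ in $\alpha$ has no terms with $\nu_1>0$, so the first summand is $q_2^{\nu_2}q_3^{\nu_3}\int\varrho(\nu_1y_1)\,dB_\nu$. Letting $s\to0$, we find
\[
\lim_{y_1\to\infty}B_\nu(y)+\lim_{s\to0}h_s(\nu)=\tfrac12\int_0^\infty F_n(v)\,dE\big(r(\nu_1N(\fc)v)\big).
\]
The $h_s$ lie in a finite dimensional space. So the second limit, as a function of good~$\nu$, is given by the coefficients of one modular form. We add this form to~$B$.

If $\nu\gg0$, then $F_n=c^+(n)$ and $r$ runs from $-\infty$ to~$\infty$. Thus $\hol(B)$ has the coefficient $c^+(n)$ at~$\nu$.

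If $\nu_2<0<\nu_3$, then $F_n(v)=c^-(|n|)\,\Gamma(0,4\pi|n|v)$. As $y_3\to\infty$, the probability measure $\frac12dE(r(u))$ concentrates at $u=y_2/\nu_3$. So the right side tends to $c^-(|n|)\,\Gamma(0,4\pi|\nu_2|y_2)$. Since $\db B=\vartheta+\alpha$, the left side tends to $b^-(\nu)\,\Gamma(0,4\pi|\nu_2|y_2)$. Hence $b^-(\nu)=c^-(|n|)$.

The form $\alpha$ does not depend on which variable we singled out. The other two sign patterns therefore follow by permuting the variables.
\end{proof}

\section{Tetrahedral and octahedral forms}\label{sec:exotic}

\subsection{Coefficients of Hilbert modular forms}

We recall two standard facts. Consider a modular form of weight one for~$K$, or a component of a harmonic cusp form such as~$\alpha$. It is a finite sum of restrictions of vectors in automorphic representations $\Pi_i$ of $\GL_2$ of weight one. Thus, for a large finite set $\Sigma$ of primes, its coefficient at $\nu\ne0$ of the relevant sign is
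\begin{equation}\label{eq:kirillov}
\sum_iW_i(\nu)\,a_i(\fb).
\end{equation}
Here $\fb$ is the part of $\nu\fc$ prime to~$\Sigma$, the $a_i$ are the Hecke eigenvalues of $\Pi_i$, and $W_i$ lies in the tensor product of the Kirillov spaces at~$\Sigma$. Along a sequence $\pi^j\to0$, a local Kirillov function is eventually a linear combination of terms $z^j$ and $jz^j$. Terms of the second kind occur only for a principal series induced from two equal characters~\cite{JL}.

Further, each $\Pi_i$ has an Artin representation~\cite{RT}. So two different ones have different eigenvalues at infinitely many primes of degree one.

\begin{lemma}\label{la:indep}
Fix a narrow ray class with modulus supported in~$\Sigma$. Suppose that $\sum w_ia_i(\fb)=0$ for all squarefree cyclic $\fb$ prime to $\Sigma$ in this class. Then the partial sum over each twist class of the $\Pi_i$ vanishes for all integral $\fb$ prime to $\Sigma$ in the ray class.
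\end{lemma}

\begin{proof}
Expand the indicator function of the ray class in characters~$\mu$. We get a linear relation among the eigenvalues of the $\Pi_i\otimes\mu$ on all squarefree cyclic ideals prime to~$\Sigma$. These ideals are the products of primes of degree one above distinct rational primes. Multiplicative functions on them that differ pairwise at infinitely many primes are linearly independent. So each isomorphism class occurs with total coefficient zero.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Over the Galois closure of $K$, the projective image of $\rho$ is the Klein four-group. So Theorem~\ref{thm:C} applies.

The adjoint $L$-function of $f$ is $\zeta_L/\zeta_K$. The Rankin--Selberg method and the class number formula give $\langle f,f\rangle\in\Qb^\times R$; see~\cite{St}. For any eigenlift, the pairing of Bruinier--Funke~\cite{BF} shows that $\gamma\langle f,f\rangle$ is algebraic. We rescale all eigenlifts by algebraic numbers so that $\gamma=-1/R$. Two of them then differ by an element of $M_1^!(\Qb)+S_1(M,\chi)$. Since $T_p$ is semisimple on cusp forms, the class of $\dot a(p)$ in $\CC/\Qb$ does not depend on the eigenlift.

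Let $\beta=\psi(\fL)$ and $\beta'=\psi(\fL')$. We will show that
\begin{equation}\label{eq:goal}
\mathsf d=\lambda\big(\dot a(\ell)-R^{-1}(\beta-\beta')\Log\fL\big)
\end{equation}
vanishes for every~$\lambda$. The theorem then follows by multiplying any eigenlift by $R$ and subtracting a multiple of~$f$.

Let $\fl$ be the prime of $K$ below~$\fL$. It has degree one and splits in~$L$. Put $k_0=1$ if $\beta=-\beta'$, and $k_0=0$ otherwise. Apply Theorem~\ref{thm:C} with $\fc=\fl^{k_0}$. Choose $\Sigma$ so that~\eqref{eq:kirillov} holds for $\alpha$ and so that it contains all primes above~$\ell M'$. Let $\fm$ be an ideal with support $\Sigma\setminus\{\fl\}$ that is divisible by the discriminant of $L/K$, and put
\[
\Xi=\{\nu\in\fc^{-1}:\nu\equiv1\bmod\fm\}.
\]

Let $\nu_0\in\Xi$ have exactly one negative conjugate. Consider the $\nu$ with the same signs that are close to $\nu_0$ at~$\Sigma$. For these, the $W_i(\nu)$ are constant, and $\nu\fc=\fl^k\fb$ with $k$ fixed and $\fb$ running through a narrow ray class. If $\fb$ is squarefree and cyclic, then $\nu$ is good, so that
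\[
b^-(\nu)=-R^{-1}a_f(N(\nu\fc))=-R^{-1}a_\psi(\nu\fc).
\]
By Lemma~\ref{la:indep}, the outer terms also agree at~$\nu_0$. If the negative conjugate is the second or the third, then the quadratic character of $L/K$ takes the value $-1$ at $\nu_0\fc$, and $a_\psi(\nu_0\fc)=0$.

So the part of $\alpha$ supported on $\Xi$ is the form in Proposition~\ref{prop:log}. Passing to this part is an algebraic combination of translations. Hence this form has two mock expansions, one from Theorem~\ref{thm:C} and one from Proposition~\ref{prop:log}. By Lemma~\ref{la:unique}, there is a modular form $h$ of weight one with
\begin{equation}\label{eq:h}
\lambda\big(c^+(N(\nu\fc))-R^{-1}\dot a_\psi(\nu\fc)\big)=h(\nu)\qquad\text{for good }\nu\gg0\text{ in }\Xi .
\end{equation}

Define polynomials by $P_{-1}=0$, $P_0=1$, and $P_{k+1}=XP_k-\chi(\ell)P_{k-1}$. Fix a cyclic ideal $\fb$ prime to~$\Sigma$. Modulo $\Qb$, both sequences $x_k=c^+(\ell^kN(\fb))$ and $x_k=R^{-1}\dot a_\psi(\fl^k\fb)$ satisfy
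\[
x_{k+1}-a_f(\ell)x_k+\chi(\ell)x_{k-1}\equiv C\,P_k(a_f(\ell))\,a_\psi(\fb),\qquad x_{-1}=0 .
\]
For the first, $C=\dot a(\ell)$ by~\eqref{eq:eigenlift}. For the second, $C=R^{-1}(\beta-\beta')\Log\fL$, because $\Log$ is a homomorphism with $\Log\fL'=-\Log\fL$. Thus, for $\nu\fc=\fl^k\fb$, equation~\eqref{eq:h} reads
\begin{equation}\label{eq:slope}
\mathsf d\,P_k'(a_f(\ell))\,a_\psi(\fb)+C(\fb)\,P_k(a_f(\ell))=h(\nu),
\end{equation}
with $C(\fb)$ independent of~$k$.

Enlarge $\Sigma$ so that~\eqref{eq:kirillov} holds for~$h$. Choose a totally positive generator $\pi$ of some power $\fl^m$, with $m\ge1$ and $\beta^m=\beta'^m=1$, that is close to $1$ at $\Sigma\setminus\{\fl\}$. Take $\nu=\pi^j\nu_0$, where $\nu_0\gg0$ is close to $1$ at $\Sigma$ and generates a cyclic ideal~$\fb$. Then $k=k_0+jm$.

If $\beta=\beta'$, then $P_k'(a_f(\ell))$ is a polynomial of exact degree three in~$j$, while $P_k(a_f(\ell))$ is linear in~$j$. The right side of~\eqref{eq:slope} has no term~$j^3$. Taking $\nu_0=1$ gives $\mathsf d=0$.

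If $\beta\ne\beta'$, then $P_k(a_f(\ell))$ is independent of~$j$, and
\[
P_k'(a_f(\ell))=\frac{(k+1)(\beta^{k+1}+\beta'^{k+1})-(\beta+\beta')P_k(a_f(\ell))}{(\beta-\beta')^2}.
\]
By the choice of $k_0$, this is linear in $j$ with nonzero slope. Comparing the coefficients of $j$ in~\eqref{eq:slope} gives a relation $\mathsf d\,a_\psi(\fb)=\sum w_ia_i(\fb)$ on the cyclic ideals of a principal ray class. Every $\Pi_i$ on the right is induced at $\fl$ from two equal characters. So none of them is a twist of the representation induced from~$\psi$. Lemma~\ref{la:indep} with $\fb=\cO_K$ gives $\mathsf d=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Let $\mathcal P$ be the set of primes $\ell\nmid M$ whose Frobenius is a half turn about a coordinate axis. These primes have a factor $\fL$ of degree one in~$L$, and they satisfy $a_f(\ell)=0$. If $\ell\in\mathcal P$ divides $n$ exactly once, Theorem~\ref{thm:A} gives
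\[
c^+(n)\equiv2\,\psi(\fL)\,a_f(n/\ell)\,\Log\fL\pmod{\Qb R}.
\]
The set $\mathcal P$ has positive density, so these $n$ have natural density one. This proves~(1).

For $\ell\in\mathcal P$, the $\ell$-units $x/x'$ in~\eqref{eq:log} have nontrivial and pairwise disjoint divisors. Together with $\varepsilon$ they are multiplicatively independent. By Baker's theorem~\cite{Ba}, $R$ and the numbers $c^+(\ell)$ with $\ell\in\mathcal P$ are linearly independent over~$\Qb$. Any other harmonic weak Maa\ss{} form for a congruence subgroup with the same shadow differs from $F$ by a weakly holomorphic form. The coefficients of such a form span a finite dimensional space over~$\Qb$. This proves~(2).
\end{proof}

\end{document}
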